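\documentclass[12pt,a4paper]{article}

\usepackage{amsfonts,amsmath,amssymb}

\title{A Bach bound for the odd $K$-groups of number fields \\ (with applications to zeta values and to the Bloch group)}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newcommand{\Li}{\mathop{\rm Li}\nolimits}
\newcommand{\Tr}{\mathop{\rm Tr}\nolimits}
\def \Z {\mathbf Z}
\def \Q {\mathbf Q}
\def \R {\mathbf R}
\def \C {\mathbf C}
\def \E {\mathbf E}
\def \PP {\mathbf P}
\def \OO {\mathcal O}
\def \XX {\mathcal X}
\def \fa {\mathfrak a}
\def \fc {\mathfrak c}
\def \fd {\mathfrak d}
\def \fp {\mathfrak p}
\def \fq {\mathfrak q}
\def \fr {\mathfrak r}

\begin{document}

\maketitle

\begin{abstract}
Let $F$ be a number field of absolute discriminant $\Delta$ and let $n \geq 2$. Under the generalized Riemann hypothesis, we show that $K_{2n-1}(F) \otimes \Q$ is spanned by polylogarithmic classes built from solutions of the $S$-unit equation, where $S$ consists of the primes of norm at most $(\log 3\Delta)^C$. The exponent depends only on $n$ and on the degree of $F$, and the shape of the bound is optimal. It follows that $\zeta_F(n)$ is given by Zagier's determinant formula with a number of terms polynomial in $\log \Delta$. We also obtain an algorithm that finds a basis of the rational Bloch group in expected time subexponential in $\log \Delta$.
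\end{abstract}

\tableofcontents

\section*{Introduction}

A theorem of E. Bach \cite{Bach} says that, under the generalized Riemann hypothesis (GRH), the class group of a number field $F$ is generated by the primes of norm $O(\log^2 \Delta)$. It underlies the subexponential algorithms for class groups and units (\cite{HM}, \cite{Buchmann}). In higher $K$-theory, the role of the units is played by the groups $K_{2n-1}(F)$, and the usual way to write down their elements is due to D. Zagier \cite{Zagier}. One chooses a finite set $S$ of primes, collects numbers $x$ such that $x$ and $1-x$ are $S$-units, and solves a linear system. The problem is to know how large $S$ must be, and how many $x$ are needed, to reach the whole of $K_{2n-1}(F) \otimes \Q$. We prove under GRH that, for fixed $n$ and fixed degree, a power of $\log \Delta$ suffices for both.

\bigskip

That the process succeeds for some $S$ is the surjectivity part of Zagier's conjecture. For $n = 2$, this follows from the work of Bloch and Suslin. It was proved for $n=3$ by A. Goncharov \cite{Goncharov} and for $n = 4$ by Goncharov and D. Rudenko \cite{GR}; see \cite{Dupont} for a survey. A. Kupers, Rudenko and I. Sierra \cite{KRS} obtain all weights by allowing multiple polylogarithms. Our theorem implies this surjectivity for every $n$ under GRH, but its point is the uniformity in $F$, which these works do not address and which is new already for $n=2$. For imaginary quadratic fields, a class of infinite order in $K_3$ is constructed in \cite{BJGRY} from a hyperbolic tessellation, and this takes $\gg \Delta^{3/2}$ tetrahedra for reasons of volume. The bound of \cite{Groenewegen} for the related problem of generating the tame kernel is also a power of $\Delta$. We refer to \cite{GGY} for recent computations in weight three. The need to search through larger and larger sets $S$ also arises in the Chabauty--Kim method \cite{DW}.

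\bigskip

In section 1, we translate the problem into its dual: we must show that, on a small set of $S$-unit solutions, the $n$-logarithm does not agree with an expression of lower weight whose coefficients are polynomials in the valuations. Section 2 estimates exponential sums over the generators of a random product of small prime ideals. These estimates are used in section 3 to count the solutions of $a+b+c=0$ in such generators, when a few of the prime factors are prescribed. The count shows that any $2n$ of these factors are almost independent of each other and of the archimedean position of the solution. In section 4, a second moment computation turns this independence into the bound, and we draw the consequences for zeta values. Section 5 contains the algorithm.

\bigskip

Several ingredients come from earlier work. Zagier already observed that the abundance of $S$-unit solutions \cite{EST} yields many solutions of his linear system; the difficulty is to show that their regulators do not vanish. The circle method was applied to smooth solutions of $a+b=c$ over $\Q$ by J. Lagarias and K. Soundararajan \cite{LS} under GRH, and by A. Harper \cite{Harper} without it. Random products of primes on the Arakelov class group are studied in \cite{BDPW}. The second moment argument uses Hoeffding's decomposition \cite{Hoeffding}, and its conclusion is a polynomial relative of Erd\H os's characterization of the logarithm among additive functions \cite{Erdos}.

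\section*{Conventions}

Throughout, $n \geq 2$ and $F$ is a number field of degree $d$, with ring of integers $\OO$, different $\fd$ and absolute discriminant $\Delta = N\fd$. We put $\Lambda := \log 3\Delta > 1$. Unless otherwise indicated, implied constants depend only on $d$ and $n$. From section 2 on we assume GRH, by which we mean the Riemann hypothesis for all unitary Hecke characters of $F$, of finite order or not.

We identify $F_\infty := F \otimes \R$ with $\R^{r_1} \times \C^{r_2}$. The letter $v$ denotes an archimedean place, $d_v$ its degree and $z_v$ the corresponding coordinate of $z$. We set $Nz := \prod |z_v|^{d_v}$ and $\psi(z) := \exp(2\pi i \Tr z)$. The measure $dz$ is self-dual for $\psi$, so that $\OO$ has covolume $\Delta^{1/2}$. Auxiliary functions on $F_\infty$ are chosen once for each signature.

Finally, $U(y)$ is the group of $S$-units, where $S$ is the set of primes of norm at most $y$, and
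$$
\mathcal U(y) := \{ x \in F \; : \; x \in U(y), \; 1-x \in U(y) \}.
$$

\section{Polylogarithms and $K$-theory}

We recall Zagier's construction and give a criterion for a finite set of arguments to produce the whole $K$-group.

\subsection{Definition} For $k \geq 2$, the \emph{single valued $k$-logarithm} is
$$
P_k(z) := \Re_k \Big( \sum_{j=0}^{k-1} \frac{2^j B_j}{j!} \log^j |z| \, \Li_{k-j}(z) \Big),
$$
where the $B_j$ are the Bernoulli numbers and $\Re_k$ is the real part for odd $k$ and the imaginary part for even $k$.

\bigskip

This function is real analytic on $\C \setminus \{0,1\}$, and it vanishes on $\R$ when $k$ is even. Let $\Sigma_k$ be the set of all archimedean places if $k$ is odd, and the set of complex places if $k$ is even. With $F^\flat := F \setminus \{0,1\}$, we get a linear map
$$
P_k^F : \Q[F^\flat] \to \R^{\Sigma_k}, \quad [x] \mapsto (P_k(x_v))_{v \in \Sigma_k}.
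$$
By a \emph{linear form} we mean a homomorphism $\lambda : F^\times \to \Q$. It acts on $\Q[F^\flat]$ by $\iota_\lambda [x] := \lambda(x)[x]$.

\subsection{Definition} The subspaces $\mathcal C_k \subset \mathcal A_k \subset \Q[F^\flat]$ are defined inductively. First, $\mathcal A_2$ is the kernel of
$$
[x] \mapsto x \wedge (1-x) \in {\textstyle\bigwedge^2} (F^\times \otimes \Q).
$$
Then $\mathcal C_k := \mathcal A_k \cap \ker P_k^F$, and $\mathcal A_{k+1}$ is the set of all $\xi$ such that $\iota_\lambda \xi \in \mathcal C_k$ for every linear form $\lambda$.

\bigskip

Let $\mathcal K_k \subset \R^{\Sigma_k}$ be the image of $K_{2k-1}(F) \otimes \Q$ under the Borel regulator, normalized as in \cite{Dupont}. All we need from $K$-theory is the following statement. The first part is due to Borel (\cite{Borel1}, \cite{Borel2}), the second to Beilinson and Deligne \cite{BD} and to de Jeu \cite{deJeu}.

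\subsection{Theorem} \label{known} \emph{Let $k \geq 2$ and $r := |\Sigma_k|$.
\begin{enumerate}
\item The regulator identifies $K_{2k-1}(F) \otimes \Q$ with $\mathcal K_k$, and $\mathcal K_k \otimes_\Q \R \to \R^{\Sigma_k}$ is bijective. For any basis $b_1, \ldots, b_r$ of $\mathcal K_k$, we have
$$
\zeta_F(k) \in \Q^\times \, \pi^{k(d-r)} \Delta^{-1/2} \det(b_1, \ldots, b_r).
$$
\item We have $P_k^F(\mathcal A_k) \subset \mathcal K_k$.
\end{enumerate}}

\subsection{Definition} Let $\mathcal E_n$ be the real vector space of functions on $F^\flat$ spanned by the functions
$$
\lambda_1(x) \cdots \lambda_{n-2}(x) \big( \lambda(x) \lambda'(1-x) - \lambda'(x)\lambda(1-x) \big)
$$
and
$$
\lambda_1(x) \cdots \lambda_{n-k}(x) P_k(x_v) \qquad (2 \leq k < n, \; v \in \Sigma_k),
$$
where $\lambda, \lambda'$ and the $\lambda_i$ are linear forms. For $c \in \R^{\Sigma_n}$, put $\Phi_c(x) := \sum_v c_v P_n(x_v)$. A finite set $\XX \subset F^\flat$ is \emph{sufficient} if no $\Phi_c$ with $c \neq 0$ agrees on $\XX$ with an element of $\mathcal E_n$.

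\subsection{Lemma} \label{dual} \emph{Let $\XX \subset F^\flat$ be finite.
\begin{enumerate}
\item The orthogonal of $\mathcal E_n$ in $\R[\XX]$ is $(\mathcal A_n \cap \Q[\XX]) \otimes \R$.
\item If $\XX$ is sufficient, then $P_n^F(\mathcal A_n \cap \Q[\XX]) = \mathcal K_n$.
\item If $\XX$ is sufficient and contained in $\mathcal U(y)$ with $y \geq 2$, it has a sufficient subset with $O(y^n)$ elements.
\end{enumerate}}

{\bf Proof : } We prove the first assertion by induction, the case $n=2$ being clear. Assume it for $n$. By theorem \ref{known}, $P_n^F$ maps $\mathcal A_n \cap \Q[\XX]$ into a $\Q$-structure of $\R^{\Sigma_n}$. Its kernel therefore commutes with extension of scalars:
$$
\mathcal E_n^\perp \cap \ker P_n^F = (\mathcal C_n \cap \Q[\XX]) \otimes \R.
$$
By definition, $\mathcal E_{n+1}^\perp$ is the intersection of the inverse images of the left hand side under the maps $\iota_\lambda$. These maps are defined over $\Q$, and the assertion follows for $n+1$.

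If $\XX$ is sufficient, no nonzero $c$ is orthogonal to $P_n^F(\mathcal E_n^\perp)$. Hence the subspace $P_n^F(\mathcal A_n \cap \Q[\XX])$ of $\mathcal K_n$ spans $\R^{\Sigma_n}$, and it must be all of $\mathcal K_n$.

Since $U(y)$ has rank $O(y)$, the restrictions to $\XX$ of $\mathcal E_n$ and of the $\Phi_c$ span a space of dimension $O(y^n)$. For the last assertion, choose that many points of $\XX$ on which evaluation is injective.

\subsection{Lemma} \label{monodromy} \emph{There is no neighborhood of $1/2$ in $\C$ on which $P_n(x)$ is a polynomial in $\log|x|$, $\log|1-x|$, $P_2(x), \ldots, P_{n-1}(x)$. For odd $n$, there is no such neighborhood in $\R$ either.}

\bigskip

{\bf Proof : } In the real case, such an identity writes $\Li_n$ as a polynomial in $\log x, \Li_1, \ldots, \Li_{n-1}$. In the complex case we reach the same conclusion: the identity is real analytic, so we may treat $\bar x$ as an independent variable and set it equal to $1/2$.

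The monodromy $\gamma_0$ around $0$ fixes the $\Li_k$ and adds $2\pi i$ to $\log x$. The monodromy $\gamma_1$ around $1$ fixes $\log x$ and subtracts $2\pi i (\log x)^{k-1}/(k-1)!$ from $\Li_k$. Thus $\gamma_0^j \gamma_1 \gamma_0^{-j}$ fixes $\log x$ and subtracts $2\pi i (\log x + 2\pi i j)^{k-1}/(k-1)!$ from $\Li_k$. The product of these automorphisms for $0 \leq j < n$, with exponents $(-1)^j \binom{n-1}{j}$, fixes $\log x, \Li_1, \ldots, \Li_{n-1}$ and adds a nonzero constant to $\Li_n$. This is a contradiction.

\section{Random products of prime ideals}

In this section, which does not involve polylogarithms, we estimate the Fourier transform of certain measures on the smooth elements of $\OO$.

\subsection{Notations} \label{param} Let $K$ be an integer, large in terms of $d$ and $n$, and let $C_0$ be large in terms of $K$. Put $\varepsilon := 1/K$. Given $y \geq \Lambda^{C_0}$, we set
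$$
u := K + \lceil K\Lambda/\log y \rceil, \qquad X := y^u, \qquad Y := 4X^{1/d}.
$$
By increasing $C_0$, we may assume that $y$ exceeds any given constant and that
$$
\Delta \leq X^\varepsilon, \qquad y \leq X^\varepsilon, \qquad u \leq \log X \leq y^\varepsilon.
$$
We write $A \preceq B$ for $|A| \leq X^{O(\varepsilon)} B$. Up to and including proposition \ref{moment}, implied constants do not depend on $K$ or $C_0$.

The letter $\ell$ denotes one of the numbers $2, 3, 5$. Let $\mathcal P_2$, $\mathcal P_3$, $\mathcal P_5$ be the sets of prime ideals with norm in
$$
(2^{-d}y, y], \qquad (6^{-d}y, 2^{-d}y], \qquad (30^{-d}y, 6^{-d}y]
$$
respectively. They are disjoint and contain no divisor of $30$. The endpoints of the interval attached to $\ell$ have ratio $\ell^d$. A \emph{random prime} of $\mathcal P_\ell$ is chosen with probability proportional to $\log N\fp/N\fp$.

The functions $\log|z_v|$ and, for complex $v$, $\arg z_v$ are local coordinates on $F_\infty^\times$. Near $1$, a Hecke character is of the form $\exp(i \langle \tau, \cdot \rangle)$ in these coordinates. We call $\tau = (\tau_v) \in \prod \R^{d_v}$ its \emph{frequency}.

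\subsection{Lemma} \label{grh} \emph{Let $\fp$ be a random prime of $\mathcal P_\ell$, let $\fq$ be an integral ideal with $N\fq \leq X$, and put $\rho := y^{-1/2 + 3\varepsilon}$.
\begin{enumerate}
\item Each value of $\fp$ has probability $\gg 1/y$ and $\ll (\log y)/y$. Moreover, $\PP(\fp \mid \fq) \leq \rho$.
\item Let $\chi$ be a Hecke character modulo $\fq$ whose frequency satisfies $|\tau| \leq X^2$. Assume either that $\chi$ is not of the form $N^{it}$, or that $\chi = N^{it}$ with $t$ a nonzero integer multiple of $2\pi/(d \log \ell)$. Then the expectation of $\chi(\fp)$, conditional on $\fp \nmid \fq$, has absolute value at most $\rho$.
\end{enumerate}}

{\bf Proof : } For any $\chi$ modulo $\fq$ with $|\tau| \leq X^2$, the analytic conductor is $X^{O(1)}$. For $2 \leq s \leq y$, GRH gives
$$
\sum_{N\fp \leq s, \; \fp \nmid \fq} \chi(\fp) \log N\fp = \delta \, \frac{s^{1+it}}{1+it} + O(s^{1/2} \log^2 X),
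$$
where $\delta = 1$ if $\chi = N^{it}$ and $\delta = 0$ if $\chi$ is not of this form (see \cite{IK}, theorem 5.15; for $\chi = N^{it}$ the pole is at $1+it$). By partial summation,
$$
\sum_{\fp \in \mathcal P_\ell, \; \fp \nmid \fq} \chi(\fp) \frac{\log N\fp}{N\fp} = \delta \int s^{it} \frac{ds}{s} + O(y^{-1/2 + 2\varepsilon}),
$$
the integral being taken over the interval attached to $\ell$. This integral equals $d \log \ell$ for $t=0$ and vanishes for the values of $t$ in the statement. The divisors of $\fq$ have total weight $O(y^{-1} \log X)$. Both assertions follow.

\subsection{Notations} \label{nu} Let $\fa$ be a product of $u$ primes of $\mathcal P_\ell$, of which at most $2n$ are prescribed and the others are random and independent. For $a \in F^\times$, we put
$$
\nu(a) := \PP(a\OO = \ell^e \fa \mbox{ for some } e \in \Z).
$$
The free power of $\ell$ serves to make the size of $a$ independent of the norms of its prime factors.

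Let $\Omega := \{ z \in F_\infty : 1/3 < |z_v| < 3 \mbox{ for all } v \}$. A \emph{test function} is a smooth function $f$ with compact support in $\Omega$ whose derivatives of order $\leq d+3$ are bounded by $1$. We set
$$
\hat\nu_f(\theta) := \sum_a f(a/Y) \nu(a) \psi(\theta a), \qquad \tilde f(\eta) := \int f(z) \psi(\eta z) \frac{dz}{Nz}.
$$
Integration by parts gives $\tilde f(\eta) \ll (1+|\eta|)^{-d-1}$.

Since $30^{-du}X \leq N\fa \leq X$, the norm of $\ell^e\fa$ can be the norm of a point of $Y\Omega$ only if $1 \leq e \ll u$. In particular, the sum runs over elements of $\OO$, and $\hat\nu_f$ is a function on $\mathbf T := F_\infty/\fd^{-1}$. An element $a$ determines the prime factors of $\fa$ up to order, so that
$$
\nu(a) \leq u! \, O(\log y)^u \, y^{2n-u} \preceq X^{-1}.
$$
Distinct points of $\OO$ are at distance $\geq 1$, so the sum has $O(X)$ terms. For the probability measure $\Delta^{1/2} d\theta$ on $\mathbf T$, we obtain
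\begin{equation} \label{parseval}
\hat\nu_f(\theta) \preceq 1, \qquad \int_{\mathbf T} |\hat\nu_f|^2 \preceq X^{-1}.
\end{equation}

The \emph{denominator} of $\alpha \in F$ is the ideal $\fq := \{ a \in \OO : a\alpha \in \fd^{-1} \}$. Then $a \mapsto \psi(\alpha a)$ is a primitive additive character of $\OO/\fq$. If $\fc$ is an integral ideal, we define the normalized Ramanujan sum
$$
g(\fq, \fc) := \prod_{\fp^k \| \fq} g_\fp, \qquad
g_\fp := \left\{ \begin{array}{cl} 1 & \mbox{if } \mathrm{ord}_\fp \fc \geq k, \\ -1/(N\fp - 1) & \mbox{if } \mathrm{ord}_\fp \fc = k-1, \\ 0 & \mbox{otherwise.} \end{array} \right.
$$

Finally, write $dz/Nz = d^1z \, ds/s$ with $s = Nz$, and let $V$ be the class number times the volume of $\{Nz = 1\}/\OO^\times$. A unit $z$ with $|z_v - 1| < 1$ for all $v$ is equal to $1$. Together with Landau's upper bound for the product of the class number and the regulator, this gives
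$$
1 \ll V \ll \Delta^{1/2} \Lambda^{d-1}.
$$
We put $\kappa_\ell := 1/(V d \log \ell)$.

\subsection{Proposition} \label{fourier} \emph{Let $f$ be a test function and $\theta = \alpha + \eta$, where $\alpha \in F$ has denominator $\fq$. Put
$$
T_v := 1 + Y|\eta_v|, \qquad Q := N\fq \prod_v T_v^{d_v},
$$
and assume that $Q \leq X^{2/3}$.
\begin{enumerate}
\item If $\fq$ is divisible by the square of a prime which is not in $\mathcal P_\ell$ and does not divide $\ell$, then $\hat\nu_f(\theta) \preceq (Q/X)^{1/2}$.
\item If $\fq$ is squarefree, then
$$
\hat\nu_f(\theta) - \kappa_\ell \, \E g(\fq, \ell\fa) \, \tilde f(Y\eta) \preceq (Q/X)^{1/2}.
$$
\end{enumerate}}

{\bf Proof : } We condition on which of the random primes divide $\fq$, and on the values of those that do. Let $\fr$ be the product of the other random primes and $m$ their number. They are independent, with the conditional law of lemma \ref{grh}. We will prove the conditional versions of both assertions with error $O(u Q^{1/2} \rho^m)$. This suffices, because
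$$
\E \rho^m \leq (\rho + \PP(\fp \mid \fq))^{u-2n} \leq (2\rho)^{u-2n} \preceq X^{-1/2}.
$$

We first fix $e$ with $1 \leq e \ll u$ and write $\ell^e \fa = \fc\fr$, where $\fc$ is no longer random. Let $G$ be the quotient of the idele class group by the group of finite unit ideles congruent to $1$ modulo $\fq$, and let $G^1$ be its compact subgroup of classes of norm one. The natural map
$$
H := F_\infty^\times \times (\OO/\fq)^\times \longrightarrow G
$$
has kernel $\OO^\times$, and its cokernel is the class group. We endow $H$ with the product of $dz/Nz$ and the uniform probability measure, and $G$ with the Haar measure that agrees with it locally. The image of this measure under the norm is $V ds/s$.

Choose finite ideles $c$ and $r$ generating $\fc$ and $\fr$, the components of $r$ at the divisors of $\fq$ being $1$. Consider on $H$ the function
$$
(z, b) \mapsto f(z/Y) \psi(\eta z) \psi(\alpha c b),
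$$
where $cb$ is read in $\OO/\fq$. Let $\Psi$ be the function on $G$ obtained by summing it over the fibers. The fiber above $(cr)^{-1}$ consists of the pairs $(a, a/c \bmod \fq)$ with $a\OO = \fc\fr$. Hence
$$
\Psi((cr)^{-1}) = \sum_{a\OO = \ell^e \fa} f(a/Y) \psi(\theta a).
$$
Let $\Psi^0$ be the average of $\Psi$ under $G^1$. The mean of $\psi(\alpha c b)$ over $b$ is $g(\fq, \fc) = g(\fq, \ell^e\fa)$, and therefore
$$
\Psi^0((cr)^{-1}) = g(\fq, \ell^e \fa) \, W(\ell^{de} N\fa), \qquad W(s) := \frac 1V \int_{Nz = s} f(z/Y) \psi(\eta z) \, d^1z.
$$

We now bound the function $D(\gamma) := \E (\Psi - \Psi^0)(\gamma r^{-1})$ on $G$. For a character $\chi$ of $G$ with frequency $\tau$, put $\langle \chi \rangle := (1 + \sum_v |\tau_v|^2/T_v^2)^{1/2}$. The fibers of $H \to G$ meet $Y\Omega \times (\OO/\fq)^\times$ in $O(1)$ points. Each invariant derivative of $f(z/Y)\psi(\eta z)$ at the place $v$ costs a factor $O(T_v)$. By Plancherel's formula,
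$$
\| \langle \chi \rangle^{d+3} \hat\Psi \|_2 \ll 1.
$$
We have $\hat D(\chi) = 0$ if $\chi$ is trivial on $G^1$, and $|\hat D(\chi)| = |\hat\Psi(\chi)| \, |\E\chi(\fp)|^m$ otherwise. In the latter case, if $|\tau| \leq X$, the last factor is at most $\rho^m$ by lemma \ref{grh}. If $|\tau| > X$, then $\langle \chi \rangle^{-3} \leq X^{-1} \leq \rho^m$, because $T_v \leq X^{2/3}$. It follows that
$$
\| \langle \chi \rangle^{d} \hat D \|_2 \ll \rho^m.
$$
Consider a coordinate box in $F_\infty^\times$ whose sides at $v$ are a small constant times $1/T_v$. It injects into $G$, and its image has measure $\gg 1/Q$. After rescaling a translate of this box to the unit cube, Sobolev's inequality gives $D(\gamma) \ll Q^{1/2} \rho^m$ for every $\gamma$.

We take $\gamma = c^{-1}$ and sum over $e$. Under our conditioning, we find
\begin{equation} \label{stepone}
\hat\nu_f(\theta) = \E \sum_{e \geq 1} g(\fq, \ell^e\fa) \, W(\ell^{de} N\fa) + O(u Q^{1/2} \rho^m).
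\end{equation}
In the first case of the proposition, $g(\fq, \ell^e\fa)$ is always zero and we are done.

In the second case, $g(\fq, \ell^e\fa) = g(\fq, \ell\fa)$ depends neither on $e \geq 1$ nor on $\fr$. Since $W(\ell^{de}N\fa) = 0$ for $e \leq 0$, it remains to evaluate $\E h(\log N\fa)$, where
$$
h(s) := \sum_{e \in \Z} W(\ell^{de} \exp s)
$$
is a function on the circle $\R/(d \log \ell)\Z$. Its mean value is $\kappa_\ell \tilde f(Y\eta)$. For $j \leq 4$, its $j$-th derivative is $O(T^j)$ with $T := \max T_v \leq Q$. The nontrivial characters of this circle correspond to the characters $N^{it}$ allowed in lemma \ref{grh}. The argument used for $D$, now in dimension one, gives
$$
\E h(\log N\fa) = \kappa_\ell \tilde f(Y\eta) + O(T^{1/2} \rho^m).
$$
Inserting this in (\ref{stepone}) completes the proof.

\section{The unit equation with prescribed factors}

We now apply the circle method. The main term will not depend on the prescribed primes, and this is the property that we will use.

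\subsection{Notations} Let $\omega$ be a family of $3u$ independent random primes, $u$ from each of $\mathcal P_2$, $\mathcal P_3$ and $\mathcal P_5$. Let $\fa_\ell$ be the product of those taken from $\mathcal P_\ell$. On
$$
Z := \{ z = (z_2, z_3, z_5) \in \Omega^3 \; : \; z_2 + z_3 + z_5 = 0 \}
$$
we use the measure $d\sigma := dz_2 \, dz_3/(Nz_2 Nz_3 Nz_5)$. We put
$$
\mathfrak S := \prod_{\fp \mid 30} \Big( 1 + \frac 1{N\fp - 1} \Big) \prod_{\fp \nmid 30} \Big( 1 - \frac 1{(N\fp - 1)^2} \Big), \qquad M := \Delta^{1/2} \kappa_2 \kappa_3 \kappa_5 \, \mathfrak S \, Y^{-d}.
$$
Note that $1 \ll \mathfrak S \ll 1$ and $M^{-1} \preceq X$.

\subsection{Proposition} \label{count} \emph{Prescribe arbitrarily at most $2n$ coordinates of $\omega$, and let $\nu_\ell$ be the function attached to $\fa_\ell$ in \ref{nu}. For every smooth function $H$ with compact support in $Z$, we have
$$
\sum_{a_2 + a_3 + a_5 = 0} H(a/Y) \, \nu_2(a_2) \nu_3(a_3) \nu_5(a_5) = M \Big( \int_Z H d\sigma + O_H(y^{-1/2}) \Big).
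$$}

{\bf Proof : } Expand $H$ in a Fourier series in $(z_2, z_3)$ on a large box, and multiply by cutoffs in $z_2$, $z_3$ and $z_5$. Since the coefficients decay rapidly, we are reduced to the case $H = \prod_\ell f_\ell(z_\ell)$ with test functions $f_\ell$, provided the error is uniform in these. The sum is then
$$
\int_{\mathbf T} \hat\nu_2 \hat\nu_3 \hat\nu_5,
$$
where $\hat\nu_\ell$ is formed with $f_\ell$. Put $G_\ell(\fq) := \E g(\fq, \ell\fa_\ell)$ and let $\varphi$ be Euler's function on ideals.

Let $R := X^{1/(20d)}$. The major arcs consist of the points $\alpha + \eta$ such that $\alpha$ has a squarefree denominator of norm $\leq R$ and $|\eta_v| \leq R/Y$ for all $v$. The difference of two distinct such $\alpha$ has norm at least $R^{-2}\Delta^{-1} > (2R/Y)^d$. Hence the arcs embed in $\mathbf T$, and those attached to different classes modulo $\fd^{-1}$ are disjoint.

\bigskip

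Let $\theta$ lie outside the major arcs. The lattice $\OO \times \fd^{-1}$ has covolume $1$. By Minkowski's theorem, it contains a nonzero pair $(q,b)$ with $|q_v| \leq Y^{1/2}$ and $|(q\theta - b)_v| \ll Y^{-1/2}$ for all $v$. Nonzero elements of $\fd^{-1}$ have norm $\geq \Delta^{-1}$, so $q \neq 0$. We take $\alpha = b/q$ and $\eta = \theta - \alpha$. The denominator $\fq$ divides $q$, and thus
$$
Q \leq \prod_v \big( |q_v| + Y |(q\theta - b)_v| \big)^{d_v} \ll X^{1/2}.
$$
A given prime can divide $\ell\fa_\ell$ for at most one value of $\ell$. If $\fq$ is not squarefree, the first part of proposition \ref{fourier} therefore applies to some $\ell$. If $\fq$ is squarefree, the same remark shows that
$$
|G_2(\fq) G_3(\fq) G_5(\fq)| \leq \varphi(\fq)^{-2} \ll N\fq^{-3/2}.
$$
In that case either $N\fq > R$ or $Y|\eta_v| > R$ for some $v$, and we use the second part of the proposition. In all cases,
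$$
\min_\ell |\hat\nu_\ell(\theta)| \preceq R^{-1/2}.
$$
By (\ref{parseval}) and the Cauchy--Schwarz inequality, the complement of the major arcs contributes $\preceq R^{-1/2} X^{-1}$.

\bigskip

The major arcs have total measure $\preceq R^{d+3}/X$, and $Q \ll R^{d+1}$ on them. Replacing each $\hat\nu_\ell$ by its main term produces an error $\preceq R^{5d} X^{-3/2} = X^{-5/4}$. What remains is
$$
\Delta^{1/2} \kappa_2\kappa_3\kappa_5 Y^{-d} \sum_{N\fq \leq R} \varphi(\fq) \prod_\ell G_\ell(\fq) \int_{|\eta_v| \leq R} \prod_\ell \tilde f_\ell(\eta) \, d\eta,
$$
where $\fq$ is squarefree. By Fourier inversion, the integral is $\int_Z H d\sigma + O(1/R)$. The sum is the expectation of $\sum_{N\fq \leq R} \prod_{\fp \mid \fq} t_\fp$, where
$$
t_\fp = \frac 1{N\fp - 1} \quad \mbox{if } \fp \mid 30\fa_2\fa_3\fa_5, \qquad t_\fp = \frac{-1}{(N\fp - 1)^2} \quad \mbox{otherwise.}
$$
The ideal $\fa_2\fa_3\fa_5$ has at most $3u$ prime factors, each of norm $\gg y$. Removing the condition $N\fq \leq R$ therefore changes the sum by at most
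$$
R^{-1/2} \prod_\fp (1 + N\fp^{1/2} |t_\fp|) \ll R^{-1/2},
$$
and the complete sum is $\prod_\fp (1 + t_\fp) = \mathfrak S (1 + O(u/y))$.

We have $u/y \leq y^{-1/2}$. After division by $M$, all other errors are $\preceq R^{-1/2}$. For $K$ large enough, they are at most $X^{-\varepsilon} \leq 1/y$.

\section{The bound}

We combine the previous section with the criterion of section 1.

\subsection{Notations} Fix a smooth function $w \geq 0$ with compact support in $\Omega$ which is positive at $1$ and at $-2$. We consider the pairs $(\omega, a)$ with $a = (a_2, a_3, a_5)$ such that $a_2 + a_3 + a_5 = 0$ and $a_\ell\OO \in \ell^\Z \fa_\ell$ for each $\ell$. We give such a pair the mass
$$
\mu(\omega, a) := M^{-1} \, \PP(\omega) \prod_\ell w(a_\ell/Y)
$$
and we attach to it
$$
z := a/Y, \qquad x := -a_2/a_5, \qquad \mbox{so that} \quad 1 - x = -a_3/a_5.
$$
The values of $x$ on the support of $\mu$ form a finite subset $\XX(y)$ of $\mathcal U(y)$.

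\subsection{Proposition} \label{moment} \emph{If $c \in \R^{\Sigma_n}$ and $\Phi \in \Phi_c + \mathcal E_n$, then
$$
|c|^2 \ll \int \Phi(x)^2 d\mu \qquad \mbox{and} \qquad \max_{\XX(y)} \Phi^2 \ll y^{n+1} \int \Phi(x)^2 d\mu.
$$
In particular, $\XX(y)$ is sufficient.}

\bigskip

{\bf Proof : } We first separate the variables $z$ and $\omega$. By Dirichlet's theorem, the restriction to $U(y)$ of a linear form $\lambda$ is a real linear combination of the functions $\mathrm{ord}_\fp a$ and $\log|a_v|$. If $a_\ell\OO = \ell^e\fa_\ell$, then
$$
e = \frac{d \log Y + \log Nz_\ell - \log N\fa_\ell}{d \log \ell}.
$$
Thus, on the support of $\mu$, $\lambda(a_\ell)$ is a linear combination of the $\log|z_{\ell,v}|$ plus a sum of functions each depending on one coordinate of $\omega$. The same is then true of $\lambda(x)$ and $\lambda(1-x)$.

Let $Z_w \subset Z$ be the open set where $\prod w(z_\ell) > 0$. On it, we also write $x = -z_2/z_5$. Let $\mathcal H$ be the space of functions on $Z_w$ spanned by the monomials of degree $\leq n$ in the $\log|z_{\ell,v}|$ and by their products with one $P_k(x_v)$, $2 \leq k < n$.

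The functions $P_n(x_v)$, $v \in \Sigma_n$, are linearly independent modulo $\mathcal H$. To see this, fix $z_5 = -2$ and fix $z = (1,1,-2)$ at all places except $v$. Then $x_v$ varies freely near $1/2$, and lemma \ref{monodromy} shows that the coefficient of $P_n(x_v)$ in any relation is zero. Let $h_1, \ldots, h_s$ be the family made of these functions and a basis of $\mathcal H$. It depends only on $n$ and on the signature. So does the positive definite matrix
$$
\Gamma_{jk} := \int_Z h_j h_k \prod_\ell w(z_\ell) \, d\sigma.
$$

By the first paragraph, on the support of $\mu$ we can write
$$
\Phi(x) = \sum_k h_k(z) J_k(\omega),
$$
where each $J_k$ is a sum of functions of at most $n$ coordinates of $\omega$. The coefficient of $P_n(x_v)$ is the constant $c_v$, so that
$$
|c|^2 \leq A := \sum_k \E J_k^2.
$$
Here and below, $\E$ refers to the product law of $\omega$. Splitting the functions of each coordinate into constants and functions of mean zero gives an orthogonal decomposition $J_k = \sum_{|I| \leq n} J_{k,I}$, where $J_{k,I}$ depends only on the coordinates in $I$. There are $O(u^n)$ pairs $(k, I)$, and $A = \sum_{k,I} \E J_{k,I}^2$.

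We apply proposition \ref{count} with $H = h_j h_k \prod w(z_\ell)$ to each value of the coordinates in $I \cup I'$. This gives
$$
\int h_j h_k J_{j,I} J_{k,I'} \, d\mu = \Gamma_{jk} \, \E(J_{j,I} J_{k,I'}) + O\big( y^{-1/2} \, \E|J_{j,I} J_{k,I'}| \big).
$$
Summing, and using the Cauchy--Schwarz inequality in the error term, we find
$$
\int \Phi^2 d\mu = \E \sum_{j,k} \Gamma_{jk} J_j J_k + O(y^{-1/2} u^n A).
$$
The main term is $\gg A$ since $\Gamma$ is positive definite. As $u^n \leq y^{n\varepsilon} \leq y^{1/4}$ and $y$ is large, we conclude that $\int \Phi^2 d\mu \gg A$. This proves the first inequality.

Each value of the coordinates in $I$ has probability $\gg y^{-n}$, so $J_{k,I}^2 \ll y^n \, \E J_{k,I}^2$ everywhere. The $h_k$ are bounded. Hence $\Phi^2 \ll u^n y^n A$ on $\XX(y)$, which gives the second inequality.

\bigskip

From now on, $K$ and $C_0$ are fixed in terms of $d$ and $n$.

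\subsection{Theorem} \label{main} \emph{For all $d \geq 1$ and $n \geq 2$, there exists a constant $C$ with the following property. Let $F$ be a number field of degree $d$ and absolute discriminant $\Delta$ for which GRH holds. Then there is a set $\XX \subset F \setminus \{0,1\}$ such that
\begin{enumerate}
\item $\XX$ has at most $(\log 3\Delta)^C$ elements;
\item for $x \in \XX$, both $x$ and $1-x$ are units at all primes of norm greater than $(\log 3\Delta)^C$;
\item each $x \in \XX$ is a quotient of two integers of $F$ all of whose conjugates have absolute value at most $(3\Delta)^C$;
\item the map $P_n^F : \mathcal A_n \cap \Q[\XX] \to \mathcal K_n \simeq K_{2n-1}(F) \otimes \Q$ is surjective.
\end{enumerate}}

{\bf Proof : } Take $y = \Lambda^{C_0}$. By proposition \ref{moment} and lemma \ref{dual}, $\XX(y)$ has a sufficient subset $\XX$ with $O(y^n)$ elements, and this subset satisfies the last condition. The conjugates of the $a_\ell$ are bounded by $3Y = 12X^{1/d}$, and $X \leq (3\Delta)^K y^{K+1}$. The first three conditions therefore hold for $C$ large.

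\bigskip

Together with theorem \ref{known}, this gives a short form of Zagier's formula.

\subsection{Corollary} \emph{In the situation of the theorem, let $r := |\Sigma_n|$. There exist $q \in \Q^\times$ and $\xi_1, \ldots, \xi_r \in \mathcal A_n$, involving at most $(\log 3\Delta)^C$ elements of $F$ in all, such that
$$
\zeta_F(n) = q \, \pi^{n(d-r)} \Delta^{-1/2} \det \big( P_n^F(\xi_1), \ldots, P_n^F(\xi_r) \big).
$$}

\subsection{Examples}

\begin{enumerate}

\item Let $F$ be a quadratic field with character $\chi$, and assume that $\chi(-1) = (-1)^{n-1}$. The classical formula for $L(n,\chi)$ as a sum of polylogarithms at roots of unity has $\Delta^{1-o(1)}$ terms. Under GRH, there is also a formula
$$
L(n,\chi) = \Delta^{-1/2} \sum_i q_i P_n(x_i), \qquad q_i \in \Q, \quad x_i \in F,
$$
with at most $2(\log 3\Delta)^C$ terms. If $F$ is imaginary, this is the corollary divided by $\zeta(n) \in \Q\pi^n$. If $F$ is real, then $[-1] \in \mathcal A_n$ has regulator in $\Q^\times \zeta(n) (1,1)$. We complete this vector to a basis of $\mathcal K_n$ with some $\xi \in \mathcal A_n \cap \Q[\XX]$. The determinant is then a rational multiple of $\zeta(n) P_n(\xi - \xi')$, where $\xi'$ is the conjugate of $\xi$.

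\item The bound on the primes cannot be replaced by $o(\log \Delta)$. Given $y \geq 3$, Linnik's theorem provides a prime $\Delta \equiv 3 \bmod 8$ with $\log \Delta \ll y$ such that $-\Delta$ is a nonresidue modulo all odd primes up to $y$. In $F = \Q(\sqrt{-\Delta})$, all primes up to $y$ are inert and $U(y) \subset \Q^\times$. For even $n$, the function $P_n$ then vanishes on $\mathcal U(y)$, although $K_{2n-1}(F)$ has rank one.

\end{enumerate}

\section{Computing the Bloch group}

In this section, $n=2$. The quotient $\mathcal A_2/\mathcal C_2 \simeq K_3(F) \otimes \Q$ is the rational Bloch group, of dimension $r_2$. We show that, for a larger value of $y$, a random search finds a sufficient set quickly.

\subsection{Theorem} \emph{Fix $d$. There is a probabilistic algorithm which, given the ring of integers of a number field $F$ of degree $d$, returns $\xi_1, \ldots, \xi_{r_2} \in \mathcal A_2$ whose classes form a basis of $K_3(F) \otimes \Q$. The answer is always correct. Under GRH, the expected running time is
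$$
\exp \big( O(\sqrt{\Lambda \log 2\Lambda}) \big), \qquad \Lambda = \log 3\Delta,
$$
plus a polynomial in the length of the input.}

\bigskip

{\bf Proof : } Let $y$ be the least integer with $\log y \geq C_0 \sqrt{\Lambda \log 2\Lambda}$. Then $y \geq \Lambda^{C_0}$, $\log X \ll \Lambda$ and $u \log 2\Lambda \ll \log y$. We will show that time $y^{O(1)}$ suffices.

We compute an LLL-reduced basis $b_1, \ldots, b_d$ of $\OO \subset F_\infty$. The set $\mathcal B$ of the sums $\sum m_i b_i$ with $|m_i| \ll Y/|b_i|$, for a suitable constant, contains $\OO \cap Y\Omega$ and has $O(Y^d \Delta^{-1/2})$ elements. We draw $T$ independent uniform pairs $(a_2, a_3) \in \mathcal B^2$, where $T$ is a large fixed power of $y$, and put $a_5 := -a_2-a_3$. By trial division, we keep the triples whose three entries lie in $U(y)$. Let $\XX$ be the set of the corresponding $x = -a_2/a_5$.

The image of $\mu$ on $\mathcal B^2$ has density $h(a) := |\mathcal B|^2 \sum_\omega \mu(\omega, a)$ with respect to the uniform law. When no prime is prescribed, we have $\nu_\ell \leq O(\log X)^u/X$. Since $M^{-1} \ll V^3 X \Delta^{-1/2}$, we get
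$$
h(a) \ll (V\Delta^{-1/2})^3 \, O(\log X)^{3u} \leq y^{O(1)}.
$$
Choose an orthonormal basis $(\Theta_i)$ of the image in $L^2(\mu)$ of the space spanned by $\mathcal E_2$ and the $\Phi_c$. It has $O(y^2)$ members, each bounded by $y^{O(1)}$ according to proposition \ref{moment}. The average of $h \Theta_i \Theta_j$ over our sample has expectation $\delta_{ij}$ and variance at most $y^{O(1)}/T$. For $T$ large enough, Chebyshev's inequality shows that, with probability at least $1/2$, the matrix of these averages is within $1/2$ of the identity in operator norm. In that event, proposition \ref{moment} gives
\begin{equation} \label{stable}
|c|^2 \ll \int \Phi^2 d\mu \leq y^{O(1)} \sum_{x \in \XX} \Phi(x)^2 \qquad \mbox{for all } c \mbox{ and all } \Phi \in \Phi_c + \mathcal E_2.
\end{equation}

The multiplicative relations among a list of elements of a number field can be computed in polynomial time \cite{Ge}. Applying this to the $x$ and $1-x$, we obtain by rational linear algebra the orthogonal projector $\Pi$ of $\Q[\XX]$ onto $\mathcal A_2 \cap \Q[\XX]$. By the first part of lemma \ref{dual}, the minimum over $\Phi$ of the sum in (\ref{stable}) is $\| \Pi \Phi_c \|^2$. Hence the matrix with columns $P_2^F(\Pi[x])$, $x \in \XX$, has all its $r_2$ singular values at least $y^{-O(1)}$. By the Cauchy--Binet formula, one of its maximal minors has absolute value at least $y^{-O(1)}$.

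There are $y^{O(1)}$ such minors. We evaluate them with guaranteed precision $y^{-C'}$ for a large constant $C'$. If one of them is certified to be nonzero, we return the corresponding elements $\Pi[x]$, which form a basis by theorem \ref{known}. Otherwise we start again. Each round takes time $y^{O(1)}$ and, under GRH, succeeds with probability at least $1/2$.

\subsection{Remark} GRH enters only through lemma \ref{grh}. Our results concern $K_{2n-1}(F) \otimes \Q$: we do not bound the index of the classes that we construct in the integral $K$-group, and we do not compute the rational factor $q$. For $n \geq 3$, we also give no bound on the heights of the coefficients of the $\xi_j$. Such a bound would require lower bounds for the regulators in smaller weights, and this is why the algorithm is stated for $n=2$ only.

\end{document}
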